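\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Zaremba's problem with weights]{Zaremba's problem in weighted Diophantine approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r_1,\ldots,r_m>0$ have sum $1$ and not all be equal. We prove that there is $c>0$ such that for every integer $N\geq2$ some $a\in\Z^m$ satisfies $\max_i\|qa_i/N\|^{1/r_i}\geq c/q$ for all $0<q<N$. This is the weighted analogue of Zaremba's conjecture, and it holds with no exceptional denominators. We prove the corresponding statement for every system of linear forms with non-uniform weights. Countably many weights can be treated at once, provided that they order one pair of coordinates in the same strict way, and for $m\times n$ matrices we obtain $\gg N^{m+n-1-\epsilon}$ solutions.
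\end{abstract}

\maketitle

\section{Introduction}

Zaremba \cite{Z} conjectured that every integer $N\geq2$ is the denominator of a reduced fraction $a/N$ whose partial quotients are bounded by an absolute constant. Write $\|\cdot\|$ for the distance to $\Z$. The conjecture then says that, for an absolute $c>0$ and every $N$, some integer $a$ satisfies
\begin{equation}\label{classical}
q\,\|qa/N\|\geq c\qquad(0<q<N).
\end{equation}
In other words, $a/N$ should behave like a badly approximable number for as long as a fraction with denominator $N$ can.

For prime $N$, an averaging argument of Korobov \cite{Ko} gives \eqref{classical} with $c$ of order $1/\log N$. Moshchevitin, Murphy and Shkredov \cite{MMS} gained a factor $\log\log N$. Niederreiter \cite{N} proved the conjecture for the powers of $2$ and of $3$, and Bourgain and Kontorovich \cite{BK} proved it for a set of denominators of density one. A proof for prime denominators has recently been announced by Shkredov \cite{S}.

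In higher dimension there is one notion of bad approximation for each choice of weights. A \emph{weight vector} is a tuple $r=(r_1,\ldots,r_m)$ of positive numbers with sum $1$. We call it \emph{uniform} if its entries are equal. The analogue of \eqref{classical} asks for $a\in\Z^m$ with
\begin{equation}\label{weighted}
q\max_{1\leq i\leq m}\|qa_i/N\|^{1/r_i}\geq c\qquad(0<q<N).
\end{equation}
Geometrically, for every $M\leq N$ the first $M$ points of the periodic sequence $qa/N$ are then as well separated on the torus, in the weighted sense and up to a constant, as any $M$ points can be. Zaremba's original question corresponds to the limiting weight $(1,0,\ldots,0)$.

For real vectors the weighted theory is well developed. Pollington and Velani \cite{PV} showed that the weighted badly approximable vectors have full Hausdorff dimension, and Kleinbock and Weiss \cite{KW} treated matrices. Badziahin, Pollington and Velani \cite{BPV} proved Schmidt's conjecture that a point of the plane can be badly approximable for several weights at once. This was strengthened by An \cite{A} and extended to all dimensions by Beresnevich \cite{Be}.

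These results do not give \eqref{weighted}. Rounding a real badly approximable vector to denominator $N$ only controls those $q$ that are at most a constant times $N^{1/(1+\max r_i)}$. Korobov's argument covers all $q$, but it again loses a factor $\log N$. We know of no result in the literature that gives \eqref{weighted} for all $N$, with $c$ independent of $N$, for any non-uniform weight. We prove it for all such weights.

\begin{theorem}\label{vectors}
For every non-uniform weight vector $r\in\R^m$ there is $c>0$ such that, for every integer $N\geq2$, some $a\in\Z^m$ satisfies \eqref{weighted}.
\end{theorem}

The proof applies to systems of linear forms. Given weight vectors $r\in\R^m$ and $s\in\R^n$, put
$$
\|y\|_r=\max_i\|y_i\|^{1/r_i},\qquad |q|_s=\max_j|q_j|^{1/s_j}.
$$
The \emph{denominator} of a rational $m\times n$ matrix $A$ is the index $N$ of the lattice $\{q\in\Z^n:Aq\in\Z^m\}$ in $\Z^n$. We measure how badly approximable $A$ is by
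$$
Z_{r,s}(A)=\inf_{q\in\Z^n\setminus\{0\}}|q|_s\Big(\|Aq\|_r+\frac1N\Big).
$$

\begin{theorem}\label{matrices}
\begin{enumerate}
\item[(i)] If at least one of $r$ and $s$ is non-uniform, there is $c>0$ such that every $N\geq2$ is the denominator of an $m\times n$ matrix $A$ with $Z_{r,s}(A)\geq c$.
\item[(ii)] Let $m\geq2$ and $\epsilon>0$. Let $(r^{(l)},s^{(l)})$, $l=1,2,\ldots$, be pairs of weight vectors with $r^{(l)}_1>r^{(l)}_2$. There are positive constants $c_0,c_1,c_2,\ldots$ such that, for every $N\geq2$, at least $c_0N^{m+n-1-\epsilon}$ matrices $A$ of denominator $N$, distinct modulo integer matrices, satisfy
$$
Z_{r^{(l)},s^{(l)}}(A)\geq c_l\qquad\text{for all }l\geq1.
$$
\end{enumerate}
\end{theorem}

After relabelling the coordinates, part (ii) covers every countable family in which the vectors $r^{(l)}$ are non-increasing and non-uniform. For $n=1$ it gives $\gg N^{m-\epsilon}$ of the $N^m$ possible numerators.

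The inequality between two weights is essential to our method. We prove nothing when $r$ and $s$ are both uniform, and in particular nothing about \eqref{classical}. Nor can we treat the weights $(1/3,2/3)$ and $(2/3,1/3)$ simultaneously.

The proof runs as follows. We choose all rows of $A$ except the second at random. They then satisfy a weak Diophantine condition, in which a small power may be lost. We take the second row to be $x$ times the first, where $x$ is an integer. Varying $x$ does not change the denominator. Since $r_1>r_2$, approximations of height $Q$ are affected only by a bounded factor when $x$ moves by at most $Q^{r_1-r_2}$. Thus the leading digits of $x$ govern the largest heights and the last digits govern the smallest. We choose the digits one at a time, going down from height $N$ to height $1$, and so they do not run out before all heights have been dealt with.

Fixing the other coordinates and building a Cantor-type set in the remaining one is the approach of \cite{BPV,A} to real vectors, where the heights are treated in increasing order. To select the digits we use a variant of the height function of Eskin, Margulis and Mozes \cite{EMM}, with the modification for invariant vectors introduced by Benoist and Quint \cite{BQ}. We prove the properties of it that we need.

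Section 2 translates the problem into one about lattices, and Section 3 studies the height function. The random rows are chosen in Section 4. The set of admissible multipliers $x$ is constructed in Section 5, and the theorems are deduced in Section 6.

Throughout, $d=m+n\geq3$. We write $|\cdot|$ for the Euclidean norm on $\R^d$ and on its exterior powers, $\lambda(\Delta)$ for the length of a shortest non-zero vector of a lattice $\Delta$, and $\Delta^*$ for the dual lattice. Euler's function is $\varphi$ and the divisor function is $\tau$. We use three classical facts from the geometry of numbers (see \cite{C}):
\begin{itemize}
\item a lattice of rank $k$ and covolume $D$ has $\lambda\leq\sqrt k\,D^{1/k}$ (Minkowski);
\item a unimodular lattice $\Delta\subset\R^d$ has $\lambda(\Delta^*)\gg_d\lambda(\Delta)^{d-1}$ (Mahler);
\item a primitive sublattice $V$ of a unimodular lattice $\Delta$ has the same covolume as $V^\perp\cap\Delta^*$.
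\end{itemize}

\section{The lattices $D_Q\Lambda_A$}

For a real $m\times n$ matrix $A$ and $Q\geq1$, let
\begin{gather*}
\Lambda_A=\{(p+Aq,\,q):p\in\Z^m,\ q\in\Z^n\},\\
D_Q=\diag(Q^{r_1},\ldots,Q^{r_m},Q^{-s_1},\ldots,Q^{-s_n}).
\end{gather*}
All the rational matrices that we construct have the form
\begin{equation}\label{rankone}
A=\frac1N\,ab^{T},\qquad a\in\Z^m,\quad b\in\Z^n,\quad\gcd(a_1b_1,N)=1.
\end{equation}
For such a matrix, $Aq$ is integral exactly when $b\cdot q\equiv0\pmod N$. So $A$ has denominator $N$, and by symmetry so does $A^T$.

The next lemma is a finite form of the correspondence of Dani \cite{D} and Kleinbock \cite{Kl}.

\begin{lemma}\label{dani}
Let $A$ be as in \eqref{rankone}, and suppose that
\begin{equation}\label{bounded}
\lambda(D_Q\Lambda_A)\geq\rho\qquad(1\leq Q\leq N).
\end{equation}
Then $Z_{r,s}(A)\geq c$ and $Z_{s,r}(A^T)\geq c$, where $c>0$ depends only on $\rho$, $r$ and $s$. If $n=1$, then also $q\|Aq\|_r\geq c$ for $0<q<N$.
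\end{lemma}

\begin{proof}
Let $w$ be the least entry of $r$ and $s$, and take $0<c<1$ with $\sqrt d\,c^{w/2}<\rho$. Suppose that $q\neq0$ and $|q|_s(\|Aq\|_r+1/N)<c$. Put $Q=|q|_s/\sqrt c$. Then
$$
1\leq Q\leq N,\qquad Q\|Aq\|_r\leq\sqrt c,\qquad |q|_s/Q=\sqrt c.
$$
Hence $D_Q\Lambda_A$ has a non-zero vector all of whose coordinates are at most $c^{w/2}$ in absolute value, contrary to \eqref{bounded}. Thus $Z_{r,s}(A)\geq c$.

The dual of $D_Q\Lambda_A$ is
\begin{equation}\label{dual}
D_Q^{-1}\{(h,\,p-A^Th):h\in\Z^m,\ p\in\Z^n\}.
\end{equation}
Up to the order and the signs of the coordinates, this is the lattice attached to $A^T$, $(s,r)$ and $Q$. Mahler's inequality and the first part now bound $Z_{s,r}(A^T)$ from below.

Finally let $n=1$ and $0<q<N$, and put $J=\lceil2/c\rceil$. By Dirichlet's theorem there are integers $1\leq j\leq J$ and $q'\equiv jq\pmod N$ with $|q'|\leq N/J$. If $q'\neq0$, then
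$$
c\leq|q'|\Big(\|Aq'\|_r+\frac1N\Big)\leq NJ^{1/w}\|Aq\|_r+\frac c2.
$$
If $q'=0$, then $jAq$ is integral while $Aq$ is not, so $\|Aq\|_r\geq J^{-1/w}$. In both cases $1/N\leq C\|Aq\|_r$ with $C=2J^{1/w}/c$. Therefore $q\|Aq\|_r\geq c/(1+C)$. It remains to decrease $c$.
\end{proof}

\section{The height function $f$}

\subsection{Definition}
Let $H=\mathrm{SL}_2(\R)$ act on the first two coordinates of $\R^d$. Write $v\in\bigwedge^k\R^d$ as $v=v'+v''$, where $v''$ consists of the coordinates whose index set contains exactly one of $1$ and $2$. This decomposition is orthogonal. The group $H$ fixes $v'$. The coordinates of $v''$ fall into fewer than $2^d$ pairs, and $H$ acts on each pair as it does on $\R^2$.

Let $\Delta\subset\R^d$ be a unimodular lattice. For a primitive sublattice $V$, let $v$ be the exterior product of a basis, and put
$$
L_R(V)=|v'|+R|v''|\qquad(R>0).
$$
If $V$ has rank $0$ or $d$, then $L_R(V)=1$.

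Fix $0<\kappa<1$ and put $\kappa_k=\kappa^{k(d-k)}$. For $V$ of rank $k$ with $0<k<d$, define
$$
R(V)=\begin{cases}(\kappa_k-|v'|)/|v''|\in(0,\infty]&\text{if }|v'|<\kappa_k,\\ 0&\text{otherwise.}\end{cases}
$$
Thus $L_R(V)<\kappa_k$ if and only if $R<R(V)$.

\begin{defn}
The \emph{height} $f(\Delta)=f_\kappa(\Delta)$ is the maximum of $1$ and of the numbers $R(V)$, where $V$ runs over the primitive sublattices of $\Delta$ of rank $1,\ldots,d-1$.
\end{defn}

The maximum exists in $[1,\infty]$, because $R(V)>1$ implies $|v|<1$, and this holds for only finitely many $V$. If $f(\Delta)$ is finite, every $V$ of rank one satisfies $\kappa_1\leq L_{f(\Delta)}(V)\leq2f(\Delta)|v|$. Hence
\begin{equation}\label{short}
\lambda(\Delta)\geq\frac{\kappa^{d-1}}{2f(\Delta)}.
\end{equation}
If $g\in H$ has operator norm at most $K$, then so does $g^{-1}$, and
\begin{equation}\label{lip}
K^{-1}R(V)\leq R(gV)\leq KR(V),\qquad f(g\Delta)\leq Kf(\Delta).
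\end{equation}

\subsection{Contraction}
Below, $V+W$ denotes the smallest primitive sublattice containing $V$ and $W$.

\begin{lemma}\label{submod}
For $R\geq1$ and primitive sublattices $V,W$ of $\Delta$,
$$
L_R(V\cap W)\,L_R(V+W)\leq16\,L_R(V)\,L_R(W).
$$
\end{lemma}

\begin{proof}
Let $g_\phi\in H$ be the rotation by $\phi$ followed by $\diag(R^{-1},R)$. For every $\phi$ we have $|g_\phi v|\leq L_R(V)$.

Rotate all the pairs in $v''$ by $\phi$ and sum the squares of their second coordinates. The result is a non-negative quadratic form in $(\cos\phi,\sin\phi)$ of trace $|v''|^2$. It is therefore at least $\frac12|v''|^2\cos^2(\phi-\phi_0)$ for some $\phi_0$. So, for at least two thirds of all angles,
$$
|g_\phi v|\geq\max\big(|v'|,\,R|v''|/\sqrt8\big)\geq L_R(V)/4.
$$
Choose an angle for which this lower bound holds for both $V\cap W$ and $V+W$. In the lattice $g_\phi\Delta$, the product of the covolumes of the intersection and the sum is at most the product of the covolumes of the two sublattices \cite[Lemma 5.6]{EMM}. The lemma follows.
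\end{proof}

Fix an integer $B$ with
\begin{equation}\label{B}
11\,d\,2^{d/4}B^{-1/4}\leq1/8,
\end{equation}
and consider the following elements of $H$:
$$
u(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad
S=\begin{pmatrix}B^{-1/2}&0\\0&B^{1/2}\end{pmatrix},\qquad
g_\xi=u(\xi)S\quad(\xi=0,\ldots,B-1).
$$

\begin{prop}\label{contraction}
If $\kappa\leq1/(16B)$ and $f(\Delta)<\infty$, then
$$
\frac1B\sum_{\xi=0}^{B-1}f(g_\xi\Delta)^{1/2}\leq\frac18f(\Delta)^{1/2}+3B.
$$
\end{prop}

\begin{proof}
Every $g_\xi$ has norm at most $K=2\sqrt B$. If $f(\Delta)\leq K^2$, then \eqref{lip} gives $f(g_\xi\Delta)^{1/2}\leq K^{3/2}\leq3B$. So suppose that $R_0=f(\Delta)/K^2>1$, and let $\V$ be the set of those $V$ with $R(V)>R_0$.

\emph{Only the members of $\V$ matter.} By \eqref{lip}, if $V\notin\V$ then $R(g_\xi V)\leq f(\Delta)/K$. A sublattice $V$ with $R(V)=f(\Delta)$ lies in $\V$ and has $R(g_\xi V)\geq f(\Delta)/K>1$. Hence
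\begin{equation}\label{max}
f(g_\xi\Delta)=\max_{V\in\V}R(g_\xi V).
\end{equation}

\emph{The set $\V$ has at most one member of each rank.} Suppose that distinct $V,W\in\V$ have rank $k$. Then $V\cap W$ and $V+W$ have ranks $k-j$ and $k+j$ with $j\geq1$. By Lemma \ref{submod},
$$
L_{R_0}(V\cap W)\,L_{R_0}(V+W)<16\kappa_k^2=16\kappa^{2j^2}\kappa_{k-j}\kappa_{k+j}.
$$
So one of these two sublattices, say $U$ of rank $k'$, has $L_{R_0}(U)<4\kappa\,\kappa_{k'}$. As $4\kappa<1$, we have $0<k'<d$ and $L_{R_0/(4\kappa)}(U)<\kappa_{k'}$. Thus
$$
R(U)>R_0/(4\kappa)\geq K^2R_0=f(\Delta),
$$
which is impossible.

\emph{Each member of $\V$ contracts on average.} For a unit vector $y\in\R^2$,
$$
|g_\xi y|\geq B^{1/2}\max\big(|y_1|/B,\ |y_2+\xi y_1/B|\big).
$$
If $|y_1|\leq1/3$, the maximum is at least $1/2$. Otherwise it is at least $\max(1,|\xi-\xi_0|)/(3B)$, where $\xi_0=-By_2/y_1$. Since
$$
\sum_{\xi=0}^{B-1}\max(1,|\xi-\xi_0|)^{-1/2}\leq6\sqrt B,
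$$
the mean of $|g_\xi y|^{-1/2}$ is at most $11B^{-1/4}$ in both cases. Apply this to the longest pair in $v''$, which has length at least $2^{-d/2}|v''|$. As $R(g_\xi V)=R(V)|v''|/|g_\xi v''|$, we obtain
$$
\frac1B\sum_\xi R(g_\xi V)^{1/2}\leq11\cdot2^{d/4}B^{-1/4}f(\Delta)^{1/2}\qquad(V\in\V).
$$
Now sum over the fewer than $d$ members of $\V$, and use \eqref{max} and \eqref{B}.
\end{proof}

\subsection{An initial bound}
The next lemma bounds the height without using any information on the second coordinates of the lattice vectors.

\begin{lemma}\label{entry}
Let $0<\theta\leq1$ and $\sqrt d\,\kappa\leq\delta<1$. Suppose that the coordinate vector $e_2$ is a primitive vector of the unimodular lattice $\Delta$. Let $\Delta'\subset\R^{d-1}$ be obtained from $\Delta$ by deleting the second coordinate. If neither $\Delta'$ nor its dual contains a vector $y\neq0$ with
\begin{equation}\label{forbidden}
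|y|\leq\delta,\qquad|y_1|\leq\delta\theta,
\end{equation}
then $f(\Delta)\leq2d^{d/2}(\delta\theta)^{-d}$.
\end{lemma}

\begin{proof}
A non-zero vector of $\Delta$ of length less than $1$ has non-zero image in $\Delta'$. In particular $\lambda(\Delta)\geq\delta\theta$.

Let $V$ have rank $k$ and $R(V)>1$, so that $|v|<\kappa_k$. We claim that
\begin{equation}\label{tilt}
|v''|>\theta|v|/2.
\end{equation}
Suppose not. Let $P$ and $P_V$ be the orthogonal projections onto $E=\R e_1+\R e_2$ and onto the span of $V$. Let $\mu_1\geq\mu_2$ be the eigenvalues of $PP_VP$ on $E$. Multiplying the first two coordinates of $\R^d$ by $\sqrt z$ multiplies the Gram determinant $|v|^2$ by
$$
\big(1+(z-1)\mu_1\big)\big(1+(z-1)\mu_2\big).
$$
Comparing coefficients of $z$ gives
$$
\mu_1(1-\mu_2)+\mu_2(1-\mu_1)=|v''|^2/|v|^2\leq\theta^2/4.
$$

If $\mu_2\leq1/2$, then $\mu_1\leq\theta^2$, so $|Py|\leq\theta|y|$ for all $y\in V$. By Minkowski's theorem, $V$ contains a vector $y\neq0$ with $|y|\leq\sqrt k\,\kappa^{d-k}\leq\delta$. Its image in $\Delta'$ satisfies \eqref{forbidden}, a contradiction.

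If $\mu_2>1/2$, then $1-\mu_2\leq\theta^2$, so $|Py|\leq\theta|y|$ for all $y\in V^\perp$. The lattice $V^\perp\cap\Delta^*$ has rank $d-k$ and covolume $|v|$, so it contains a vector $y\neq0$ with $|y|\leq\sqrt{d-k}\,\kappa^k\leq\delta$. The number $y_2=y\cdot e_2$ is an integer, hence zero. Thus $y$ defines a vector of the dual of $\Delta'$ satisfying \eqref{forbidden}, again a contradiction. This proves \eqref{tilt}.

Minkowski's theorem also gives $|v|\geq(\delta\theta/\sqrt d)^{d-1}$. Together with \eqref{tilt}, this yields $R(V)\leq1/|v''|\leq2d^{d/2}(\delta\theta)^{-d}$.
\end{proof}

\section{The regular matrices $A'$}

From now on $m\geq2$. We consider $(m-1)\times n$ matrices $A'$ with rows indexed by $1,3,\ldots,m$, and we use the merged weight vector
$$
r'=(r_1+r_2,\,r_3,\ldots,r_m).
$$
Let $D'_Q$ be the diagonal matrix attached to $(r',s)$. Fix $\eta>0$ so small that
\begin{equation}\label{eta}
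\eta<r_1+r_2,\qquad B^{\eta d/2}\leq2^{r_2}.
\end{equation}

\begin{defn}
Let $0<\delta<1$ and $N\geq2$. We call $A'$ \emph{$\delta$-regular up to $N$} for the weights $(r,s)$ if the following holds. For every integer $t\geq0$ with $B^t\leq N$, neither $D'_{B^t}\Lambda_{A'}$ nor its dual contains a vector $y\neq0$ with $|y|\leq\delta$ and $|y_1|\leq\delta B^{-\eta t}$.
\end{defn}

For example, when $m=2$ and $n=1$, the number $A'=a_1/N$ is regular as soon as $q^{1+\eta}\|qa_1/N\|>\delta^2$ for $0<q<N$. This is far weaker than \eqref{classical}.

We shall show that most matrices of the form \eqref{rankone} are regular. The first two lemmas deal with composite moduli. A \emph{random unit} is a uniformly distributed element of $(\Z/N\Z)^\times$.

\begin{lemma}\label{units}
Let $b$ be a random unit, and let $z\not\equiv0\pmod N$, $0<x\leq1$ and $0<\nu<1$. Then
$$
\PP(\|bz/N\|\leq x)\ll_\nu x^{1-\nu}.
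$$
If moreover $xN/\gcd(z,N)\geq N^\nu$, this probability is $\ll_\nu x$.
\end{lemma}

\begin{proof}
Put $M=N/\gcd(z,N)\geq2$. Modulo $1$, the number $bz/N$ is uniformly distributed over the reduced fractions of denominator $M$. The probability is therefore zero if $x<1/M$. In general, M\"obius inversion bounds it by
$$
2x+2\tau(M)/\varphi(M)\ll_\nu x+M^{\nu-1}.
$$
If $x\geq1/M$, then $M^{\nu-1}\leq x^{1-\nu}$. If $xM\geq N^\nu$, then $M^{\nu-1}\leq x$.
\end{proof}

\begin{lemma}\label{kernel}
Let $s\in\R^n$ be a weight vector, and let $b_1,\ldots,b_n$ be independent random units. The probability that there is $q\in\Z^n\setminus\{0\}$ with
\begin{equation}\label{zero}
b\cdot q\equiv0\pmod N,\qquad|q_j|\leq\delta N^{s_j}\quad(1\leq j\leq n)
\end{equation}
tends to $0$ as $\delta\to0$, uniformly in $N$.
\end{lemma}

\begin{proof}
Fix $\delta<1$, and put $Q_j=\delta N^{s_j}$ and $\nu=\frac14\min_js_j$. Assume first that $N$ is so large that $Q_j\geq N^{2\nu}$ for all $j$. Since $Q_j<N$, a solution of \eqref{zero} has at least two non-zero coordinates.

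Fix an index $i$, and fix $q_j$ and $b_j$ for all $j\neq i$. Put $z=\sum_{j\neq i}b_jq_j$. If these data extend to a solution with $q_i\neq0$, then
$$
z\not\equiv0\pmod N,\qquad\gcd(z,N)=\gcd(q_i,N),\qquad\|b_i^{-1}z/N\|\leq Q_i/N.
$$

Consider first the solutions with $\gcd(q_i,N)\leq N^\nu$ for some $i$. By the second part of Lemma \ref{units}, the probability that such a solution exists is
$$
\ll\sum_i\frac{Q_i}N\prod_{j\neq i}Q_j\ll\delta^n.
$$

Any other solution has two non-zero coordinates $q_i$ and $q_j$ with $\gcd(q_j,N)>N^\nu$. There are at most $2Q_j\tau(N)N^{-\nu}$ such values of $q_j$. By the first part of Lemma \ref{units}, with $\nu/2$ in place of $\nu$, a suitable $q_i$ exists with probability $\ll N^{\nu/2}Q_i/N$. So these solutions contribute $\ll\tau(N)N^{-\nu/2}$.

The implied constants depend only on $s$. Hence, for any $\epsilon'>0$, there are $\delta$ and $N_0$ such that the probability is at most $\epsilon'$ for all $N\geq N_0$. Decreasing $\delta$ preserves this. Once $\delta<1/N_0$, there are no solutions at all for $N<N_0$.
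\end{proof}

\begin{prop}\label{regular}
Let $A'=ab^T/N$, where the $m-1$ coordinates of $a$ and the $n$ coordinates of $b$ are independent random units. The probability that $A'$ is not $\delta$-regular up to $N$ tends to $0$ as $\delta\to0$, uniformly in $N$.
\end{prop}

\begin{proof}
Apply Lemma \ref{kernel} to $(b,s)$ and to $(a,r')$. We may then discard the event that $b\cdot q\equiv0\pmod N$ for some $q\neq0$ with $|q_j|\leq\delta N^{s_j}$. We may also discard the event that $a\cdot h\equiv0\pmod N$ for some $h\neq0$ with $|h_i|\leq\delta N^{r'_i}$. Let $Q=B^t\leq N$.

A forbidden vector of $D'_Q\Lambda_{A'}$ has $q\neq0$, because $\delta<1$. It also has $|q_j|\leq\delta Q^{s_j}$, which leaves $O(Q)$ values of $q$. With $z=b\cdot q$, it satisfies
$$
\|a_1z/N\|\leq\delta Q^{-r'_1-\eta},\qquad\|a_iz/N\|\leq\delta Q^{-r'_i}\quad(i\geq3).
$$
Condition on $b$. For $z\not\equiv0$, Lemma \ref{units} with $\nu=\eta/4$ shows that these inequalities hold with probability
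$$
\ll\delta^{1/2}Q^{-(1+\eta)(1-\eta/4)}\leq\delta^{1/2}Q^{-1-\eta/2}.
$$

By \eqref{dual}, a forbidden vector of the dual lattice has
$$
h\neq0,\qquad|h_1|\leq\delta Q^{r'_1-\eta},\qquad|h_i|\leq\delta Q^{r'_i}\quad(i\geq3).
$$
Since $\eta<r'_1$, this leaves $O(Q^{1-\eta})$ values of $h$. With $z=a\cdot h$, it satisfies $\|b_jz/N\|\leq\delta Q^{-s_j}$ for all $j$. Condition on $a$. For $z\not\equiv0$, these inequalities hold with probability $\ll\delta^{1/2}Q^{-1+\eta/4}$.

Outside the discarded events, the probability of failure is thus
$$
\ll\delta^{1/2}\sum_{t\geq0}B^{-\eta t/2}\ll\delta^{1/2},
$$
with implied constants independent of $N$ and $\delta$.
\end{proof}

\section{The Cantor-type set $\K_0$ of multipliers}

Given $A'$ and $x\in\Z$, let $A(x)$ be the $m\times n$ matrix obtained from $A'$ by inserting $x$ times its first row as row number two. Since $x$ is an integer,
\begin{equation}\label{shear}
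\Lambda_{A(x)}=u(x)\Lambda_{A(0)}.
\end{equation}

\begin{prop}\label{cantor}
Let $(r^{(l)},s^{(l)})$, $l\geq1$, be pairs of weight vectors with $r_1^{(l)}>r_2^{(l)}$, and let $0<\delta_l<1$. There are constants $\rho_l>0$ with the following property. Let $N\geq2$ and $I=\lceil\log_BN\rceil$. Suppose that, for every $l$, the matrix $A'$ is $\delta_l$-regular up to $N$ for $(r^{(l)},s^{(l)})$. Then there are at least $(B/2)^I$ integers $0\leq x<B^I$ such that
$$
\lambda\big(D^{(l)}_Q\Lambda_{A(x)}\big)\geq\rho_l\qquad\text{for all }l\geq1\text{ and }1\leq Q\leq N.
$$
\end{prop}

Here $D_Q^{(l)}$ is the matrix $D_Q$ for the $l$-th pair of weights. The proof occupies the rest of this section. None of its constants depends on $N$ or $A'$.

We choose the digits of $x$ in base $B$ from left to right. Put $x_I=0$ and
$$
x_i=Bx_{i+1}+\xi_i,\qquad\xi_i\in\{0,\ldots,B-1\}\qquad(i=I-1,\ldots,0).
$$
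Then $x=x_0$ satisfies $0\leq x-B^ix_i<B^i$ for each $i$.

\subsection{The lattices $\Delta_{t,i}$}
Fix one pair of weights and drop the index $l$. Put
$$
\gamma=r_1-r_2>0,\qquad\beta=r_1+r_2\leq1,\qquad\kappa=\min\Big(\frac1{16B},\frac\delta{\sqrt d}\Big).
$$
Throughout, $t$ runs over the integers with $1\leq B^t\leq N$. The first two diagonal entries of $Z_t=S^{\gamma t}D_{B^t}$ both equal $B^{\beta t/2}$, so $Z_t$ commutes with $H$. Define
$$
\Delta_{t,i}=Z_tS^{-i}\Lambda_{A(B^ix_i)}.
$$
This lattice depends on the digits only through $x_i$. We record three facts about it.

\medskip
\textbf{Fact 1.} \emph{For $i<I$ we have $\Delta_{t,i}=g_{\xi_i}\Delta_{t,i+1}$.}

Indeed, $Su(x)S^{-1}=u(Bx)$. By \eqref{shear}, it follows that $\Delta_{t,i}=Z_tu(x_i)S^{-i}\Lambda_{A(0)}$. Moreover,
$$
u(x_i)S^{-i}=u(\xi_i)\,u(Bx_{i+1})\,S^{-i}=u(\xi_i)S\,u(x_{i+1})S^{-i-1}.
$$

\medskip
\textbf{Fact 2.} \emph{If $i=\lceil\beta t\rceil$, then $f(\Delta_{t,i})^{1/2}\leq C'2^{r_2t}$ for a constant $C'$, whatever the value of $x_i$.}

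The matrix $Z_tS^{-\beta t}$ has second diagonal entry $1$, and deleting this entry leaves $D'_{B^t}$. So the lattice $Z_tS^{-\beta t}\Lambda_{A(B^ix_i)}$ has $e_2$ as a primitive vector, and deleting its second coordinate gives $D'_{B^t}\Lambda_{A'}$. By regularity, Lemma \ref{entry} applies with $\theta=B^{-\eta t}$. The lattice $\Delta_{t,i}$ is the image of this one under $S^{\beta t-i}$, which has norm at most $\sqrt B$. Hence \eqref{lip} gives
$$
f(\Delta_{t,i})\leq2\sqrt B\,d^{d/2}\delta^{-d}B^{\eta dt},
$$
and the claim follows from \eqref{eta}.

\medskip
\textbf{Fact 3.} \emph{If $i=\lfloor\gamma t\rfloor$, then $\lambda(D_{B^t}\Lambda_{A(x)})\geq\lambda(\Delta_{t,i})/(2\sqrt B)$, whatever the later digits of $x$.}

We have $D_{B^t}u(y)D_{B^t}^{-1}=u(B^{-\gamma t}y)$. Therefore
$$
D_{B^t}\Lambda_{A(x)}=u\big(B^{-\gamma t}(x-B^ix_i)\big)\,S^{i-\gamma t}\,\Delta_{t,i}.
$$
The argument of $u$ lies in $[0,1)$. So the element of $H$ on the right, and also its inverse, has norm at most $2\sqrt B$.

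\subsection{The potential $\Phi_i$}
Call $t$ \emph{active at stage $i$} if $\lfloor\gamma t\rfloor\leq i\leq\lceil\beta t\rceil$. Put
$$
\Phi_i=\sum_{t\text{ active at stage }i}2^{\gamma t-i}f(\Delta_{t,i})^{1/2}.
$$
This is a function of $x_i$. We claim that there is a constant $C$ such that
\begin{equation}\label{drift}
\Phi_I\leq C,\qquad\frac1B\sum_{\xi_i=0}^{B-1}\Phi_i\leq\frac14\Phi_{i+1}+C\quad(0\leq i<I).
\end{equation}

Consider first the terms with $i=\lceil\beta t\rceil$. For these, $2^{\gamma t-i}\leq2^{-2r_2t}$. By Fact 2, they contribute at most $C'\sum_{t\geq0}2^{-r_2t}$ to $\Phi_i$. At stage $I$ there are no other terms, since $\lceil\beta t\rceil\leq I$.

Now let $i<I$. We may assume that $\Phi_{i+1}$ is finite. Every other $t$ that is active at stage $i$ is also active at stage $i+1$, and its coefficient has doubled. By Fact 1 and Proposition \ref{contraction}, the mean contribution of these terms is at most
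$$
\frac28\,\Phi_{i+1}+3B\sum_{t:\ \gamma t<i+1}2^{\gamma t-i}\leq\frac14\Phi_{i+1}+\frac{6B}{1-2^{-\gamma}}.
$$
This proves \eqref{drift}. The last estimate is the step that needs $r_1>r_2$.

\subsection{The collections $\K_i$}
Restore the index $l$, and let $C_l$ be the constant in \eqref{drift}. Put
$$
\Psi_i=\sum_{l\geq1}\frac{\Phi_i^{(l)}}{2^lC_l}.
$$
Then $\Psi_I\leq1$, and the mean of $\Psi_i$ over $\xi_i$ is at most $\Psi_{i+1}/4+1$.

Let $\K_I=\{0\}$. For $i<I$, let $\K_i$ consist of those $x_i=Bx_{i+1}+\xi_i$ with $x_{i+1}\in\K_{i+1}$ and $\Psi_i\leq4$. For each $x_{i+1}\in\K_{i+1}$, the mean of $\Psi_i$ is at most $2$. By Markov's inequality, at least half of the digits $\xi_i$ are retained. Hence
$$
\#\K_0\geq(B/2)^I.
$$

Let $x\in\K_0$, fix $l$ and $t$, and take $i=\lfloor\gamma t\rfloor$ for the $l$-th pair of weights. Then $t$ is active at stage $i$, and its coefficient is at least $1$. Thus $f(\Delta_{t,i})^{1/2}\leq2^{l+2}C_l$. By \eqref{short} and Fact 3, $\lambda(D^{(l)}_{B^t}\Lambda_{A(x)})$ is bounded below by a positive constant independent of $t$, $x$, $N$ and $A'$.

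Finally, each $Q\in[1,N]$ lies in $[B^t,B^{t+1})$ for one of our values of $t$. Passing from $B^t$ to $Q$ changes $\lambda$ by a factor of at most $B$. This proves Proposition \ref{cantor}. \qed

\section{A lower bound for the number of matrices}

We first prove Theorem \ref{matrices}(ii). We may assume that $\epsilon<1$. Choose $B$ satisfying \eqref{B} and $B^{\epsilon/2}\geq2$. For each $l$, choose $\eta_l$ as in \eqref{eta}.

By Proposition \ref{regular}, there are numbers $\delta_l$, independent of $N$, such that the random matrix $A'=ab^T/N$ fails to be $\delta_l$-regular for the $l$-th weights with probability at most $2^{-l-1}$. So at least half of the $\varphi(N)^{d-1}$ pairs $(a,b)$ give a matrix that is regular for every $l$. Two pairs give the same matrix modulo integer matrices exactly when they are related by $(a,b)\mapsto(za,z^{-1}b)$ for a unit $z$. We therefore have at least $\varphi(N)^{d-2}/2$ distinct matrices $A'$.

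For each of them, Proposition \ref{cantor} provides at least
$$
(B/2)^I\geq N^{1-\epsilon/2}
$$
multipliers $x$. These lie in $[0,BN)$, so they occupy at least $N^{1-\epsilon/2}/B$ residue classes modulo $N$. Since $a_1b_1$ is a unit, different classes give matrices $A(x)$ that are distinct modulo integer matrices.

Each $A(x)$ has the form \eqref{rankone}, with $a_2=xa_1$, and so has denominator $N$. By Lemma \ref{dani}, it satisfies $Z_{r^{(l)},s^{(l)}}(A(x))\geq c_l$ for every $l$, where $c_l>0$ is independent of $N$. The number of matrices obtained is at least
$$
\frac{\varphi(N)^{d-2}N^{1-\epsilon/2}}{2B}\gg_{d,\epsilon}N^{d-1-\epsilon}.
$$
This proves part (ii).

If $r$ is non-uniform, we relabel the rows so that $r_1>r_2$, and part (i) follows from part (ii). If $s$ is non-uniform, we carry out the construction for $n\times m$ matrices with the weights $(s,r)$, and then use the statement about transposes in Lemma \ref{dani}. Finally, taking $n=1$ and using the last assertion of Lemma \ref{dani} gives Theorem \ref{vectors}. \qed

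\end{document}
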